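\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{rem}{Remark}
\newtheorem{defin}{Definition}

\newcommand{\IT}{\mathbb{T}}
\newcommand{\IR}{\mathbb{R}}
\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\vep}{\varepsilon}
\newcommand{\pf}{\noindent\textbf{Proof.} }
\newcommand{\done}{$\qquad\blacksquare$\medskip}

\begin{document}

\title[Entropy growth and cutoff for almost every map]
{Entropy growth and cutoff for almost every measure preserving
diffeomorphism of the torus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study how a smooth, Lebesgue-measure preserving map of the
$d$-dimensional torus brings a sharply localized state to equilibrium under
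noise of size $\sigma\to0$.

For almost every such map, in the sense of prevalence, the Boltzmann-Gibbs
entropy of the state started at a typical point grows at the rate $h$, the
sum of the positive Lyapunov exponents, until it saturates at time
$d\ln(1/\sigma)/h$. No ergodicity or hyperbolicity is assumed. On the set
where no exponent vanishes we prove that the state reaches equilibrium at
this time with a cutoff in total variation. Thus the constant found by
Fannjiang and Wo{\l}owski for irreducible toral automorphisms governs the
relaxation of almost every nonlinear map. Both results also hold for the
noiseless dynamics with coarse-grained initial and final states. The proofs
combine a second moment estimate with Yomdin's theory of volume growth and
the return time theorem of Ornstein and Weiss.
\end{abstract}
\maketitle

\section{Introduction}

How long does a chaotic conservative system take to forget an initial state
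known to precision $\sigma$? A classical heuristic, in the spirit of Krylov
\cite{Kr}, counts cells. A $d$-dimensional phase space has $\sigma^{-d}$ cells
of size $\sigma$. After $n$ steps the image of one cell should meet $e^{hn}$
of them, where $h$ is the Kolmogorov-Sinai (KS) entropy. The physical entropy
should therefore grow with slope $h$, and equilibrium should set in at time
\begin{equation}\label{law}
\frac dh\ln(1/\sigma).
\end{equation}
The linear growth was supported numerically by Latora and Baranger \cite{LB},
and its range of validity was questioned in \cite{FPV}. The count itself gives
only a lower bound on the time. The image of a cell winds around the phase
space, and nothing in the count prevents it from visiting the same cells many
times over. In this paper we show that (\ref{law}) is correct for almost every
map.

Let $d\ge2$ and let $\cD$ be the group of $C^\infty$ diffeomorphisms of
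$\IT^d=\IR^d/\IZ^d$ which preserve Lebesgue measure. For $F\in\cD$ consider the
Markov chain
\begin{equation}\label{chain}
X_{k+1}=F(X_k)+\sigma\xi_k ,
\end{equation}
where the $\xi_k$ are independent with a common density $g$. Densities evolve
by the operator $G_\sigma U$, where $Uf=f\circ F^{-1}$ and $G_\sigma$ is
convolution with the law of $\sigma\xi_0$. We write
\[
\ell=\ln(1/\sigma),
\]
and $a_\sigma\approx b_\sigma$ means that $a_\sigma/b_\sigma\to1$ as
$\sigma\to0$.

Fannjiang and Wo{\l}owski \cite{FW} introduced the dissipation time
$n_{diss}$, the first time at which $(G_\sigma U)^n$ has norm less than $1/e$
on mean zero $L^2$ functions. For an ergodic, diagonalizable toral automorphism
they proved $n_{diss}\approx\ell/\hat h$, where $\hat h$ is the least entropy
per dimension of an irreducible block. For an irreducible automorphism this is
exactly (\ref{law}). Their proof is arithmetic and is tied to linear maps.
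For nonlinear Anosov maps the order $\ell$ was established, with non-matching
constants, in \cite{FNW}. Bounds in terms of mixing rates are given in
\cite{FI,CDE}. Iyer, Lu and Nolen \cite{ILN} obtained mixing times of order
$\ell$ for piecewise affine expanding maps. They asked whether (\ref{chain})
has a cutoff. They also noted that there was no continuous version of the
theorem of Chatterjee and Diaconis \cite{CD}, by which almost every bijection
of a finite set makes a random walk mix rapidly.

Our results, stated in Section \ref{sMain}, concern the state started at a
Lebesgue-typical point $x$. Let $h(x)$ be the sum of the positive Lyapunov
exponents at $x$. For almost every $F\in\cD$ the Boltzmann-Gibbs entropy at
times $n$ of order $\ell$ is
\[
-\big(d\ell-h(x)n\big)_+ +o(\ell)
\]
(Theorem \ref{tEnt}). The map may be nonergodic, and it may have elliptic
islands or zero exponents. If no exponent at $x$ vanishes, the distance to
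equilibrium falls from its maximal value to zero at time (\ref{law})
(Theorem \ref{tCut}). This covers almost every Anosov map in every dimension.
The same holds when the noise acts only in the first and the last step, that
is, when the deterministic dynamics is observed at resolution $\sigma$.

The words ``almost every'' cannot be dropped (Remark \ref{rEx}). Nor is the
result a matter of hyperbolicity alone. In dimension three and higher, the time
(\ref{law}) is in general shorter than the combined time needed to stretch
the weakest unstable and stable directions from size $\sigma$ to size one.

Our method is a second moment estimate. We perturb $F$ once, by a smooth
random diffeomorphism made of independent local translations at all scales,
and iterate the resulting fixed map. The squared $L^2$ norm of the transition
density is an integral over loops, formed by two paths with common endpoints.
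If some point of the first path is isolated in the loop, a local translation
acts there and nowhere else, and averaging over it opens the loop. Otherwise
the first path is pieced together from the second. There are few ways of doing
this, and Yomdin's theory bounds the weight of each.

The model for this argument is the theory of cutoff at the entropic time for
random finite chains \cite{BLPS,BCS,BP} and for almost all moduli \cite{EV}.
The idea of computing a second moment only over typical paths comes from
there. Perturbations localized at points of an orbit are basic in the study of
prevalent maps \cite{KH}; for a recent use of independent local parameters see
\cite{GE}. The difficulty here is that a smooth perturbation offers only
$\sigma^{-o(1)}$ parameters of useful size, against $\sigma^{-d}$ states.

Section \ref{sRel} contains the statements and rewrites the problem in terms of
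paths. Section \ref{sLoop} proves the loop estimates. The entropy law is
derived in Section \ref{sEnt} and the cutoff in Section \ref{sCut}. Two
standard facts are proved in the Appendix.

\section{Relaxation time}\label{sRel}

\subsection{Equilibrium and Boltzmann-Gibbs entropy}
We fix a probability density $g$ on $\IR^d$ which is a non-increasing function
of $|\xi|$ and satisfies $g(\xi)\le C(1+|\xi|)^{-d-\beta}$ for some $\beta>0$.
The density $g_\sigma$ of $\sigma\xi$ on $\IT^d$ is then at most
$C\sigma^{-d}$. The uniform density on a ball is allowed. So are the Gaussian
and stable noises of \cite{FW}, with Fourier multipliers
$e^{-\vep|k|^{2\alpha}}$; for these $\sigma=\vep^{1/(2\alpha)}$.

Throughout, $p_n(x,\cdot)$ denotes either of the densities
\[
(G_\sigma U)^n\delta_x\quad\text{(noisy)},\qquad
G_\sigma U^{n-1}G_\sigma\,\delta_{Fx}\quad\text{(coarse-grained)}.
\]
The second is the law of (\ref{chain}) when only $\xi_0$ and $\xi_{n-1}$ are
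kept. The Boltzmann-Gibbs entropy is
\[
S_n(x)=-\int p_n(x,y)\ln p_n(x,y)\,dy\ \in\ [-d\ell-C,\,0].
\]

Let $\lambda_1(x)\ge\dots\ge\lambda_d(x)$ be the Lyapunov exponents and
$h(x)=\sum_i\lambda_i(x)_+$. By Pesin's formula, $\int h$ is the KS entropy.
The \emph{Pesin set} is the set where no exponent vanishes. By \cite{Pe} it is,
up to a null set, a countable union of ergodic components of positive measure.
Each component consists of finitely many \emph{pieces}, which $F$ permutes
cyclically and on which the return map is Bernoulli. We write $\pi_x$ for the
uniform probability density on the piece containing $x$. The natural
equilibrium at time $n$ for a state started at $x$ is $\pi_{F^nx}$. We use
$|\cdot|$ both for distance and for Lebesgue measure.

\subsection{Relaxation time of almost every map}\label{sMain}
We use prevalence \cite{Ch,HSY} in its two-sided form for groups.

\begin{defin}\label{dAE}
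A property holds for almost every $F\in\cD$ if there is a compactly supported
Borel probability measure $\bP$ on $\cD$ such that, for all $F_1,F_2\in\cD$,
the map $F_1\circ\Phi\circ F_2$ has the property for $\bP$-almost every $\Phi$.
\end{defin}

Our measure $\bP$ is explicit (Section \ref{sPert}) and can be supported in any
$C^\infty$ neighborhood of the identity. For even $d$ it can be supported on
symplectic maps, so the results hold within the symplectic group as well.

In the following three theorems $\sigma\to0$, and $n=n(\sigma)$ is any sequence
with $n/\ell\to\tau\in(0,\infty)$. The first theorem is the cell count.

\begin{thm}\label{tLow}
For every $F\in\cD$ and $\delta>0$ there are sets $E_x\subset\IT^d$, depending
on $\sigma$, such that $|E_x|\le e^{-(d-\tau h(x)-\delta)\ell}$ and
$\int_{E_x}p_n(x,y)\,dy\to1$ in Lebesgue measure with respect to $x$.
\end{thm}

The next two are the main results. Their exceptional sets of maps do not
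depend on $\tau$ or on the sequence $n(\sigma)$.

\begin{thm}\label{tEnt}
For almost every $F\in\cD$,
\[
\frac{S_n(x)}{\ln(1/\sigma)}\longrightarrow-\big(d-\tau h(x)\big)_+
\qquad\text{in }L^1(dx).
\]
\end{thm}

\begin{thm}\label{tCut}
For almost every $F\in\cD$ and every ergodic component $A$ of its Pesin set,
\[
\|p_n(x,\cdot)-\pi_{F^nx}\|_1\longrightarrow
\begin{cases}2,&\tau<d/h,\\ 0,&\tau>d/h,\end{cases}
\]
in measure with respect to $x\in A$. Here $h$ is the value of $h(x)$ on $A$.
\end{thm}

For $d=2$ the Pesin set is all of $\{h>0\}$. If $F\in\cD$ is Anosov, it is
mixing and $\pi_x=1$. In that case let the \emph{relaxation time} $n_{rel}(x)$
be the first $n$ with $\|(G_\sigma U)^n\delta_x-1\|_1<1/e$. This distance is
non-increasing in $n$, so Theorem \ref{tCut} gives the following.

\begin{cor}
For almost every Anosov map $F\in\cD$, with the noise of \cite{FW},
\[
n_{rel}(x)\approx\frac{d}{2\alpha\,h_{KS}(F)}\ln(1/\vep)
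\]
in measure with respect to $x$. The same is true for any threshold in $(0,2)$
in place of $1/e$.
\end{cor}

\begin{rem}\label{rEx}\rm
Let $F_0$ be a cat map of $\IT^2$ with exponent $\lambda$, and let
$F=F_0\times F_0^2$ on $\IT^4$. Then $d/h=4/(3\lambda)$. By Theorem \ref{tLow},
applied to the first factor, there is no relaxation for $\tau<2/\lambda$. So
$F$ is exceptional. This is the effect of the slowest block found in
\cite{FW}. It disappears under almost every small perturbation of $F$.
\end{rem}

\begin{rem}\rm
The operator norms in \cite{FW,ILN} measure the worst initial state, while we
treat a typical one. We do not determine the worst-case constants. At points
where $h(x)>0$ and some exponent vanishes, we prove the entropy law but not the
cutoff.
\end{rem}

\subsection{Calculating the density}\label{sCalc}
Fix $C_0$ and let $n\le C_0\ell$. Each of the following changes alters
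$p_n(x,\cdot)$ by $o(1)$ in $L^1$, uniformly in $x$.

First, we assume that $\ell^3$ is an integer. This moves $\ell$ by at most
$\ell^{-2}$. For $\sigma'\ge\sigma$, monotonicity of $g$ gives
$g_{\sigma'}\ge(\sigma/\sigma')^dg_\sigma$, so the error is $O(n\ell^{-2})$.

Second, in the coarse-grained case we add noise of size $e^{-\ell^2}$ at the
intermediate steps. With probability $1-o(1)$ this moves $F(X_{n-1})$ by
$o(\sigma)$. The error is $o(1)$ because translations are continuous in $L^1$.

Third, we condition each $\xi_k$ on $|\xi_k|\le R:=\ell^{2/\beta}$. The error
is $O(nR^{-\beta})$.

We call the result the \emph{reduced chain}. It has the form
$X_{k+1}=F(X_k)+v_k$, with independent $v_k$ and $|v_k|\le R\sigma$. We write
$\Pr$ for its law when $X_0$ is uniform. Then every $X_k$ is uniform.

Put $\rho=\exp(-\ell^{1/10})$. Probability densities
$\gamma_0,\dots,\gamma_{n-1}$ are \emph{admissible} if all are supported in
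$B(0,\rho)$, and $\gamma_0,\gamma_{n-1}$ are supported in $B(0,R\sigma)$ and
bounded by $C\sigma^{-d}$. The densities of the $v_k$ are admissible. For a
path $X=(x_0,\dots,x_n)$ define
\[
e_k(X)=\gamma_k(x_{k+1}-Fx_k),\qquad D_{s,t}=DF(x_{t-1})\cdots DF(x_s).
\]
We regard $e_k$ as an edge joining $x_k$ and $x_{k+1}$. Since $F$ preserves
measure, $e_k$ integrates to one in either endpoint. Hence \emph{a product of
edges without cycles has integral one}.

A \emph{weight} is a Borel function $\chi$ of $X$ and of the matrices
$DF(x_k)$, with values in $[0,1]$. It defines a kernel
\[
K[\chi](x_0,x_n)=\int\chi(X)\prod_{k=0}^{n-1}e_k(X)\,dx_1\dots dx_{n-1}.
\]
The transition density of the chain is $K[1]$.

For a matrix $D$ with singular values $s_i$ let
\[
J(D)=\prod_i\max(1,s_i)=\max_{0\le j\le d}\|\wedge^jD\|.
\]
This is the norm of $D$ on the full exterior algebra, so it is
submultiplicative. Finally, a time $s$ is \emph{crowded} for $X$ if
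$|x_s-x_k|\le\rho$ for some $k\ne s$.

\section{Loop estimates}\label{sLoop}

Fix $F_1,F_2\in\cD$ and let $F=F_1\circ\Phi\circ F_2$, where $\Phi$ has the law
$\bP$ constructed below. Expectation over $\Phi$ is denoted by $\bE$. All maps
$F(\cdot)+v$ and their inverses lie in one compact set $\cK\subset\cD$. Let
$L\ge2$ bound the first two derivatives of the maps in $\cK$. Constants may
depend on $\cK$, $g$ and $C_0$.

Part i) of the next theorem bounds the size of the density. Part ii) says
that, after time (\ref{law}), a much stronger noise at a middle step does not
change it.

\begin{thm}\label{tLoop}
For every $\delta>0$ there is $\eta>0$ with the following properties for large
$\ell$. Let $n\le C_0\ell$, let the $\gamma_k$ be admissible, and let $\chi$ be
a weight which vanishes unless
\begin{itemize}
\item[(C1)] at most $\eta\ell$ times are crowded,
\item[(C2)] $J(D_{1,n-1})\ge e^{b\ell}$.
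\end{itemize}

i) In $L^2(\IT^d\times\IT^d)$ we have
$\bE\|K[\chi]\|_2^2\le e^{\delta\ell}+e^{(d-b+\delta)\ell}$.

ii) Fix $\theta>0$. Suppose that $b\ge d+2\delta$, that $1<t_1<t_2<n-2$, and
that $\chi$ also vanishes unless
\begin{itemize}
\item[(C3)] $\|D_{1,t_1}\|\ge e^{(1+2\delta)\ell}$ and
$\|D_{t_2+1,n-1}^{-1}\|\ge e^{(1+2\delta)\ell}$,
\item[(C4)] $t_1$ and $t_2$ are not crowded.
\end{itemize}
Let $t\in\{t_1,t_2\}$, and suppose that $\chi$ is $Ce^{\theta\ell}$-Lipschitz
in the matrix $DF(x_t)$. Define $K'$ by replacing $\gamma_t$ with a probability
density $\gamma_t'$, where both are supported in $B(0,e^{-2\theta\ell})$. Then
\[
\bE\|K[\chi]-K'[\chi]\|_2^2\le\exp(-\ell^{3/10}).
\]
\end{thm}

This theorem and its applications rest on three classical results. We call a
map on $[0,1]^d$ a \emph{$q$-chart} if its derivatives of orders $1,\dots,q$
are bounded by one.

\medskip
\textbf{I. The Yomdin--Gromov reparametrization lemma} \cite{Yo,Gr}

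{\em Let the derivatives of orders $1,\dots,q$ of $f:[0,1]^d\to\IR^d$ be
bounded by $N\ge1$. Then the preimage of any unit ball is covered by the images
of at most $C(d,q)N^{d/q}$ $q$-charts $\psi:[0,1]^d\to[0,1]^d$ such that
$f\circ\psi$ is a $q$-chart.}

\medskip
\textbf{II. The Ornstein--Weiss return time theorem} \cite{OW,Sh}

{\em Let $\mu$ be an ergodic invariant probability measure and $\mathcal P$ a
finite partition. For $\mu$-almost every $x$, the first return time of $x$ to
its atom of $\bigvee_{i<k}F^{-i}\mathcal P$ is
$\exp(kh_\mu(F,\mathcal P)+o(k))$.}

\medskip
\textbf{III. Pesin's local product structure} \cite{Pe,BaPe}

{\em Let $A$ be an ergodic component of the Pesin set. There is $\omega>0$ such
that $A$ is, up to arbitrarily small measure, a finite disjoint union of sets
$\Gamma$ of the following kind. There are measurable maps
$u,s:\Gamma\to\IT^d$ with
\[
|F^{-k}z-F^{-k}u(z)|+|F^kz-F^ks(z)|\le C_\Gamma e^{-\omega k},\qquad k\ge0,
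\]
and the image of Lebesgue measure on $\Gamma$ under $(u,s)$ is absolutely
continuous with respect to the product of its marginals.}

\medskip
Here $\Gamma$ is a subset of a Pesin block with small diameter. The points
$u(z)$ and $s(z)$ are the intersections of the local unstable and stable
manifolds of $z$ with two fixed transversals. The last assertion follows from
the absolute continuity of the two laminations and Fubini's theorem.

\subsection{Structure of the perturbation}\label{sPert}
Let $V_1,\dots,V_d$ be smooth divergence-free fields on $\IR^d$, supported in
$B(0,3d)$ and equal to the coordinate fields on $B(0,2d)$. They are obtained by
cutting off linear stream functions. For even $d$ they can be taken
Hamiltonian.

Fix a large $j_0$. A \emph{cell} of level $j\ge j_0$ is a pair $\iota=(j,z)$
with $z\in2^{-j}\IZ^d/\IZ^d$. Let $w_\iota$ be independent random vectors with
a common Lipschitz density $\nu$ supported in the unit ball. Let
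$\varphi_\iota$ be the time-one map of the field
\[
2^{-j^2}\sum_iw_{\iota,i}V_i\big(2^j(x-z)\big).
\]
List the cells by increasing level, and let $\bP$ be the law of
\[
\Phi=\lim_{N\to\infty}\varphi_{\iota_N}\circ\dots\circ\varphi_{\iota_1}.
\]
We have $\|\varphi_\iota^{\pm1}-\mathrm{id}\|_{C^k}\le C_k2^{jk-j^2}$, and
level $j$ has $2^{jd}$ cells. These bounds are summable for every $k$. So the
limit exists in $C^\infty$, uniformly in $w$, and all partial compositions lie
in a fixed compact set. They tend to the identity as $j_0\to\infty$.

We use only the following property of $\bP$. Put $M(r)=\exp(C\ln^2r)$ with $C$
large.

\begin{lem}\label{lPert}
For every $x\in\IT^d$ and every small $r$ there is a $\sigma$-algebra
$\cG=\cG(x,r)$ such that:

a) $F(y)$ and $DF(y)$ are $\cG$-measurable whenever $|y-x|>r$;

b) given $\cG$, the point $F(x)$ has a density whose supremum and Lipschitz
constant are at most $M(r)$;

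c) given $\cG$, the matrix $DF(x)$ is a $C$-Lipschitz function of $F(x)$.
\end{lem}

\pf Let $j$ be the least integer with $C_12^{-j}\le r$, where $C_1$ is a large
constant. Apply $F_2$ and all factors of level less than $j$ to $x$. Let $z$ be
the grid point of level $j$ nearest to the result, with ties broken by a fixed
rule, and let $\iota=(j,z)$. Let $\cG$ be generated by $\iota$ and all
$w_{\iota'}$ with $\iota'\ne\iota$. Since $\iota$ is determined by the lower
levels, $w_\iota$ has density $\nu$ given $\cG$.

Write $F=\Psi_+\circ\varphi_\iota\circ\Psi_-$. The maps $\Psi_\pm$ are
$\cG$-measurable and lie in a fixed compact set. The factors of level $j$
together move points by less than $2^{-j}$. Hence $\varphi_\iota$ is the
translation by $2^{-j^2}w_\iota$ near $\Psi_-x$. If $C_1$ is large, it is the
identity near $\Psi_-y$ for $|y-x|>r$, which gives a). The point $u=F(x)$ has
the conditional density
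\[
2^{dj^2}\nu\big(2^{j^2}(\Psi_+^{-1}u-\Psi_-x)\big),
\]
and $DF(x)=D\Psi_+(\Psi_+^{-1}u)\,D\Psi_-(x)$. This gives b) and c). \done

Consider a nonnegative integrand containing an edge $e_s$, at fixed values of
the integration variables. Suppose that all its other factors evaluate $F$ and
$DF$ only at distance greater than $r$ from $x_s$. By a) and b), its
expectation does not decrease when $e_s$ is replaced by $M(r)$. We call this
\emph{cutting} the edge.

\subsection{Paths which copy a given path}
The following form of Yomdin's volume estimate is proved in the Appendix.

\begin{lem}\label{lYom}
For every $\delta>0$ there are $r_*>0$ and $C$ with the following property. Let
$f_1,\dots,f_m\in\cK$, $z_0,\dots,z_m\in\IT^d$ and $0<r,r'\le r_*$. Write
$f^{(k)}=f_k\circ\dots\circ f_1$. Let $S$ be the set of $y\in B(z_0,r)$ such
that $f^{(k)}y\in B(z_k,r_*)$ for $0<k<m$ and $f^{(m)}y\in B(z_m,r')$. Then
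\[
\int_S\|\wedge^jDf^{(m)}(y)\|\,dy\le Ce^{\delta m}\,r^{d-j}(r')^{j-\delta},
\qquad0\le j\le d.
\]
\end{lem}

Given $Y=(y_0,\dots,y_n)$, we say that a segment $X[s,t]=(x_s,\dots,x_t)$
\emph{copies} $Y$ if all but at most $\eta\ell$ of its terms lie within $\rho$
of the set $\{y_0,\dots,y_n\}$. No order is prescribed.

\begin{lem}\label{lCopy}
For every $\delta>0$ there is $\eta>0$ such that the following holds for large
$\ell$. Let $F$ be any of the maps above, let the $\gamma_k$ be admissible, and
fix $Y$, $x_0=y_0$, $x_n=y_n$ and $1<t<n-1$. Then
\begin{align}
\int_{X[1,n-1]\text{ copies }Y}J(D_{1,n-1})\prod_{k=0}^{n-1}e_k\
dx_1\dots dx_{n-1}&\le e^{(d+\delta)\ell},\label{copyA}\\
\int_{X[1,t]\text{ copies }Y}\|D_{1,t}\|\prod_{k=0}^{t-1}e_k\
dx_1\dots dx_t&\le e^{(1+\delta)\ell},\label{copyB}\\
\int_{X[t,n-1]\text{ copies }Y}\|D_{t,n-1}^{-1}\|\prod_{k=t}^{n-1}e_k\
dx_t\dots dx_{n-1}&\le e^{(1+\delta)\ell}.\label{copyC}
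\end{align}
\end{lem}

\pf Take $r_*$ from Lemma \ref{lYom} for $\delta'=\delta/(C_0+3)$. A
\emph{tube} is a set of segments given by conditions $x_k\in B(z_k,r_*)$, one
for each $k$. We first show that the segments contributing to each integral lie
in at most $e^{\delta'\ell}$ tubes.

Divide the time interval into blocks of length $m=\lfloor\ell^{1/20}\rfloor$,
the last possibly shorter. Suppose a block contains a time $s$ with
$|x_s-y_i|\le\rho$. All jumps $|x_{k+1}-Fx_k|$ are at most $\rho$, so
throughout the block
\[
|x_k-F^{k-s}y_i|\le(m+1)L^m\rho<r_*.
\]
There are at most $m(n+1)$ choices of $(s,i)$. The blocks with no such time
have total length at most $\eta\ell$. On these we take each $z_k$ from a fixed
$r_*$-net, of cardinality $N_*$. The number of tubes is at most
\[
\big(m(n+1)+1\big)^{n/m+1}N_*^{\eta\ell}\le e^{\delta'\ell},
\]
provided $\eta$ is small.

Fix a tube and put $r=LR\sigma$. In (\ref{copyA}) use the variables $x_1$ and
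$v_k=x_{k+1}-Fx_k$, $1\le k\le n-2$. The Jacobian is one, and the $v_k$ are
integrated against probability densities. For fixed $v_k$, the map
$x_1\mapsto x_{n-1}$ is a composition of maps in $\cK$, with derivative
$D_{1,n-1}$. The product $e_0e_{n-1}$ is at most $C\sigma^{-2d}$. It vanishes
unless $x_1\in B(Fx_0,r)$ and $x_{n-1}\in B(F^{-1}x_n,r)$. By Lemma \ref{lYom}
with $r'=r$, summed over $j$, the tube contributes at most
$C\sigma^{-2d}e^{\delta'n}r^{d-\delta'}$. Summing over the tubes gives
(\ref{copyA}).

For (\ref{copyB}) only the edge $e_0\le C\sigma^{-d}$ is kept apart. Lemma
\ref{lYom} with $r'=r_*$ and $j=1$ bounds the contribution of a tube by
$C\sigma^{-d}e^{\delta'n}r^{d-1}$. For (\ref{copyC}) the argument is the same,
starting from $x_{n-1}$ and using the maps $F^{-1}(\cdot-v_k)$. \done

\subsection{Proof of Theorem \ref{tLoop}}
Take $\eta$ from Lemma \ref{lCopy}. We have
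\begin{equation}\label{loop}
\|K[\chi]\|_2^2=\int\chi(X)\chi(Y)\prod_{k=0}^{n-1}e_k(X)e_k(Y),
\end{equation}
where the integral is over all pairs of paths with $x_0=y_0$ and $x_n=y_n$. The
$2n$ edges form a single cycle. Call $s\in[1,n-1]$ \emph{free} if $x_s$ is at
distance greater than $\rho$ from every other $x_k$ and from every $y_k$. Under
(C1), a segment of $X[1,n-1]$ without free times copies $Y$.

\medskip
\textbf{Part i).}
If $s$ is free, drop both weights and cut $e_s(X)$. No cycle remains, so these
loops contribute at most $nM(\rho)=e^{o(\ell)}$ in expectation. If no time is
free, drop $\chi(Y)$ and integrate over $X$ first. By (C2) and (\ref{copyA})
the result is at most $e^{(d-b+\delta)\ell}$. The remaining integral over $Y$
equals one.

\medskip
\textbf{Part ii).}
The squared norm of $K[\chi]-K'[\chi]$ is given by (\ref{loop}), with the signed
function $\gamma_t-\gamma_t'$ in place of $\gamma_t$ on both paths. By (C4) we
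may restrict the integral to paths $X$ for which $t$ is not crowded. Put
$\rho_1=\exp(-\ell^{3/10})$, so that
\[
M(\rho)=\exp(C\ell^{1/5}),\qquad M(\rho_1)=\exp(C\ell^{3/5}).
\]

Suppose first that $|x_t-y_k|>\rho_1$ for all $k$. Fix $X$ and $Y$, and
condition on $\cG(x_t,\rho_1)$. Only $\chi(X)$ and $e_t(X)$ remain random. By
Lemma \ref{lPert}, the conditional expectation of their product is
\[
\int f(u)\,(\gamma_t-\gamma_t')(x_{t+1}-u)\,du,
\]
where $f$ is $CM(\rho_1)e^{\theta\ell}$-Lipschitz. The function
$\gamma_t-\gamma_t'$ has mean zero and is supported in
$B(0,e^{-2\theta\ell})$. So this integral is $O(M(\rho_1)e^{-\theta\ell})$. The
other edges contain no cycle, and the integral of their absolute value is at
most $2$. The contribution of these loops is therefore exponentially small in
$\ell$.

In the remaining loops $|x_t-y_k|\le\rho_1$ for some $k$. In particular $t$ is
not free. We take absolute values and replace $\gamma_t-\gamma_t'$ by the
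admissible density $(\gamma_t+\gamma_t')/2$, at the cost of a factor $4$. There
are four cases.

\emph{Case 1: no time is free.} As in part i), the contribution is at most
$e^{(d-b+\delta)\ell}\le e^{-\delta\ell}$.

\emph{Case 2: there are free times $s<t<s'$.} Drop the weights, and cut
$e_s(X)$ and then $e_{s'}(X)$. Now $x_t$ and $y_k$ lie in different components
of a graph without cycles, so they are independent and uniform. Summing over
$s,s',k$ gives at most $Cn^3M(\rho)^2\rho_1^d$.

\emph{Case 3: some $s>t$ is free, and no time before $t$ is.} Then $X[1,t_1]$
copies $Y$. Of the weights we keep only this fact and the first inequality in
(C3). Neither involves $F$ or $DF$ at $x_s$, so we may cut $e_s(X)$. Integrate
out $x_{t_1+1},\dots,x_{n-1}$ and apply (\ref{copyB}). The contribution is at
most $nM(\rho)e^{-\delta\ell}$.

\emph{Case 4: some $s<t$ is free, and no time after $t$ is.} Then
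$X[t_2+1,n-1]$ copies $Y$. Keep the second inequality in (C3), cut $e_s(X)$,
integrate out $x_1,\dots,x_{t_2}$, and apply (\ref{copyC}). The bound is the
same as in Case 3.

Since $d\ge2$, all these contributions are $o(\rho_1)$. \done

\section{Growth of the Boltzmann-Gibbs entropy}\label{sEnt}

To pass from expectations to almost every map we use the following remark.
Suppose that for each $\ell$ with $\ell^3\in\mathbb N$ we have polynomially
many nonnegative functions of $\Phi$, each with expectation at most
$\exp(-\ln^2\ell)$ for large $\ell$. The expectations are summable, so almost
surely the sum of these functions tends to zero as $\ell\to\infty$. This lets
us treat all times up to $C_0\ell$ at once, for all integers $C_0$ and all
rational values of the other parameters.

\subsection{Typical paths}
We check that the reduced chain satisfies the conditions of Theorem
\ref{tLoop}. Let $c=1/(10\ln L)$, so that $L^{c\ell}=\sigma^{-1/10}$. For large
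$\ell$,
\begin{equation}\label{shadow}
|X_{s+k}-F^kX_s|\le|k|L^{|k|}R\sigma\le\sigma^{4/5},\qquad|k|\le c\ell.
\end{equation}

\begin{lem}\label{lExp}
For every $F\in\cD$ the following hold uniformly in
$0\le s\le t\le n\le C_0\ell$.

a) If $\phi$ is measurable and $F$-invariant, then $\phi(X_s)-\phi(X_0)\to0$ in
probability. If a set $P$ is invariant under a power of $F$, then
$\Pr(X_s\in P,\ X_t\notin F^{t-s}P)\to0$.

b) For each $j$, in probability,
\[
\ln\|\wedge^jD_{s,t}\|=(t-s)(\lambda_1+\dots+\lambda_j)(X_0)+o(\ell).
\]
In particular $\ln J(D_{s,t})=(t-s)h(X_0)+o(\ell)$.
\end{lem}

\pf a) The points $X_{s+k}$ and $F^kX_s$ in (\ref{shadow}) are both uniform.
By Lusin's theorem, $\phi(X_{s+k})-\phi(F^kX_s)\to0$ in probability for every
measurable $\phi$. Both claims follow by applying this a bounded number of
times.

b) Let $k=t-s\le c\ell$. By (\ref{shadow}) we have
$\|D_{s,t}-DF^k(X_s)\|\le\sigma^{1/2}$, while all singular values of both
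matrices are at least $\sigma^{1/10}$. So the claim follows from Oseledets'
theorem and a).

A longer interval splits into boundedly many blocks of lengths between
$c\ell/5$ and $c\ell/2$. The claim holds for each block and for each pair of
consecutive blocks. This gives the upper bound. The lower bound is a simple
case of the avalanche principle \cite{GS}. Consider the event
$\lambda_j(X_0)-\lambda_{j+1}(X_0)\ge\kappa>0$, and let $Q_i$ be $\wedge^j$ of
the derivative along the $i$-th block. Outside a set of probability $o(1)$,
\[
Q_i/\|Q_i\|=a_ib_i^{*}+O(e^{-\kappa c\ell/6})
\]
with unit vectors $a_i,b_i$. The estimate for consecutive blocks gives
$|b_{i+1}^{*}a_i|\ge e^{-o(\ell)}$. Multiplying, we get
$\|\prod Q_i\|\ge e^{-o(\ell)}\prod\|Q_i\|$. As $\kappa$ is arbitrary, the
lower bound holds at every $j$ where the spectrum has a gap. It is trivial for
$j=0,d$. Between such indices $\lambda_1+\dots+\lambda_j$ is linear in $j$ and
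$\ln\|\wedge^jD_{s,t}\|$ is concave. So it holds for all $j$. \done

The next fact follows from Theorem II (cf. \cite{STV}); see the Appendix.

\begin{lem}\label{lRec}
Let $F\in\cD$. For almost every $x$ with $h(x)>0$ there is $\zeta>0$ such that,
for all small $r$, we have $|F^kx-x|>r$ whenever $0<|k|\le r^{-\zeta}$.
\end{lem}

\begin{lem}\label{lIso}
For $\bP$-almost every $\Phi$, uniformly in $0\le t\le n\le C_0\ell$,
\[
\Pr\big(h(X_0)>0\text{ and $t$ is crowded}\big)\to0.
\]
Hence, on $\{h(X_0)>0\}$, the number of crowded times is $o(\ell)$ in
probability.
\end{lem}

\pf Let $N_i=2^{i-1}\lfloor c\ell\rfloor$ and $r_i=\exp(-(\ln\ell)^{3^i})$. Let
$\mathcal E_i(t)$ be the event that $h(X_0)>0$ and $|X_s-X_t|\le r_i$ for some
$s$ with $0<|s-t|\le N_i$. We show by induction on $i\ge1$ that, almost surely,
$\Pr(\mathcal E_i(t))\to0$ uniformly in $t$. This suffices, because $N_i\ge n$
for some fixed $i$, and $r_i\ge\rho$ for large $\ell$.

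The case $i=1$ follows from (\ref{shadow}), Lemma \ref{lRec} with $r=2r_1$, and
Lemma \ref{lExp} a) for the indicator of $\{h>0\}$.

For the induction step let $N_i<|s-t|\le2N_i$, and let $u=t\pm N_i$ lie between
$s$ and $t$. Consider the event that $|X_s-X_t|\le r_{i+1}$, while $X_u$ is at
distance greater than $r_i$ from all other points of the segment from $s$ to
$t$. Its probability is an integral over this segment. Cutting the edge $e_u$
separates $x_s$ from $x_t$. So the expected probability is at most
\[
CM(r_i)\,r_{i+1}^d\le\exp(-\ln^2\ell).
\]
Almost surely, then, the sum of these probabilities over $s$ and $t$ tends to
zero. Outside these events, $\mathcal E_{i+1}(t)$ is contained in
$\mathcal E_i(t)\cup\mathcal E_i(t-N_i)\cup\mathcal E_i(t+N_i)$, where times
outside $[0,n]$ are omitted. \done

\subsection{Proof of Theorem \ref{tLow}}
We may use the reduced chain and assume $\delta<1$. Partition $\IT^d$ into
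cubes of side $r\approx\sigma^{1-\delta/(2d)}$. Divide $[0,n]$ into boundedly
many blocks, of lengths $m\le c\ell$ so small that $mL^mR\sigma\le r$. On each
cube $DF^m$ varies by $O(L^{3m}r)=o(1)$.

Suppose the chain enters a block in the cube with center $z$. By
(\ref{shadow}), it leaves the block in one of at most $CJ(DF^m(z))$ cubes. This
number is comparable to $J$ of the derivative along the block. For each $x$ we
thus obtain a tree of possible sequences of cubes. By Lemma \ref{lExp}, with
probability $1-o(1)$ the product of the branching numbers along the actual
sequence is at most $N_x=e^{(\tau h(x)+\delta/3)\ell}$, where $x=X_0$.

A uniformly random descent in the tree follows each such sequence with
probability at least $1/N_x$. So there are at most $N_x$ of them. Let $E_x$ be
the union of their last cubes. Then $|E_x|\le r^dN_x$, as required. \done

\subsection{Proof of Theorem \ref{tEnt}}
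Put $H(x)=(d-\tau h(x))_+$. Let $b,\delta>0$ be rational, and let $\chi$ be the
indicator of (C1) and (C2). By Theorem \ref{tLoop} i), almost surely
\[
\|K[\chi]\|_2^2\le e^{((d-b)_++2\delta)\ell}
\]
for all large $\ell$ and all $n\le C_0\ell$. With
$N=e^{((d-b)_++3\delta)\ell}$ it follows that
\[
\iint(K[\chi]-N)_+\le\|K[\chi]\|_2^2/N\to0.
\]
Let $E=\{x:b<\tau h(x)<b+\delta\}$. By Lemmas \ref{lExp} and \ref{lIso},
$\Pr(X_0\in E,\ \chi=0)\to0$. Hence $p_n-K[\chi]\to0$ in $L^1(E\times\IT^d)$.
On $E$ we have $(d-b)_+\le H+\delta$. Therefore
\begin{equation}\label{upper}
\int\big(p_n(x,y)-e^{(H(x)+4\delta)\ell}\big)_+\,dy\to0
\end{equation}
in measure on $E$. As $b$ varies, these sets cover $\{h>0\}$. On $\{h=0\}$,
(\ref{upper}) holds because $p_n\le C\sigma^{-d}$.

By (\ref{upper}), the set where $p_n(x,\cdot)>2e^{(H(x)+4\delta)\ell}$ carries
mass $o(1)$. Since $\ln p_n\le d\ell+C$, we get
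$-S_n\le(H+4\delta+o(1))\ell$ in measure. In the other direction, $-S_n\ge0$,
and Jensen's inequality gives
\[
-S_n(x)\ge\ln(1/|E_x|)\int_{E_x}p_n(x,y)\,dy-\ln2.
\]
So $-S_n\ge(H-\delta-o(1))\ell$ in measure, by Theorem \ref{tLow}. As $\delta$
is arbitrary and $S_n/\ell$ is bounded, the theorem follows. \done

\section{Coarse-grained states and cutoff}\label{sCut}

Theorem \ref{tLoop} ii) allows us to insert noise of a much larger size $a$ at
two middle times. Between them we need only a mixing estimate at scale $a$ with
a crude constant. This is available for every map.

\subsection{Mixing at a coarse scale}

\begin{lem}\label{lMix}
Let $F\in\cD$ and let $A$ be an ergodic component of its Pesin set. There is a
constant $C_A$ such that, if $a\to0$ and $m\ge C_A\ln(1/a)$, then
\[
\int_A\|G_aU^mG_a\delta_x-\pi_{F^mx}\|_1\,dx\to0.
\]
\end{lem}

\pf Let $\omega$ be as in Theorem III. Write $m=m_1+m_2$ with $|m_1-m_2|\le1$.
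Up to $o(1)$ in $L^1(dx\,dy)$, the kernel $1_A(x)(G_aU^mG_a\delta_x)(y)$ equals
\[
k_m(x,y)=\int_Ag_a(x-F^{-m_1}z)\,g_a(y-F^{m_2}z)\,dz.
\]
Assume that $e^{-\omega m/2}=o(a)$. On a set $\Gamma$ from Theorem III we may
replace $z$ by $u(z)$ in the first factor and by $s(z)$ in the second, with
$L^1$ error $o(1)$. Approximate the density of $(u,s)$, with respect to the
product of its marginals, in $L^1$ by a finite sum of products of bounded
functions. Each term then factors into two integrals over $\Gamma$, in which we
replace $u(z)$ and $s(z)$ by $z$ again. Thus for every $\kappa>0$ there are
finitely many bounded functions $f_i,f_i'$, supported in $A$ and independent of
$a$ and $m$, with
\begin{equation}\label{rank}
\limsup\Big\|k_m-\sum_iG_aU^{-m_1}f_i\otimes G_aU^{m_2}f_i'\Big\|_1\le\kappa.
\end{equation}

Let $\Pi$ be averaging over the pieces of $A$. Let $f$ be bounded and supported
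in $A$, with $\Pi f=0$. Since $G_af\to f$ in $L^1$,
\[
\int f(x)k_m(x,\cdot)\,dx=G_aU^mf+o(1)\quad\text{in }L^1.
\]
Since the return maps to the pieces are mixing,
$\langle f,G_aU^{-m_1}f_i\rangle\to0$. So (\ref{rank}) gives
$\limsup\|G_aU^mf\|_1\le\kappa\|f\|_\infty$ for every $\kappa$. Hence
$\|G_aU^mf\|_1\to0$. In the same way $\|G_aU^{-m}f\|_1\to0$.

Take $C_A=5/\omega$. Then these two limits also hold with $m_1$ and $m_2$ in
place of $m$. In (\ref{rank}) we may therefore replace $f_i,f_i'$ by
$\Pi f_i,\Pi f_i'$. These functions have finite orbits under $U$, so we may
also drop $G_a$. Thus $k_m$ is within $o(1)$ of a function supported in
$A\times A$ which is constant on each product $P\times P'$ of pieces. The
integral of $k_m$ over $P\times P'$ is $|P\cap F^{-m}P'|+o(1)$. This identifies
the constants and proves the lemma. \done

\subsection{Proof of Theorem \ref{tCut}}
If $\tau<d/h$, Theorem \ref{tLow} shows that $p_n(x,\cdot)$ concentrates on a
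set of vanishing measure. The densities $\pi_{F^nx}$ are uniformly bounded for
$x\in A$, so the distance tends to $2$.

Let $\tau>d/h$. If $j$ exponents on $A$ are positive, then $h\le j\lambda_1$.
Since the exponents sum to zero, also $h\le(d-j)|\lambda_d|$. Hence
\[
\frac1{\lambda_1}+\frac1{|\lambda_d|}\le\frac dh<\tau.
\]
We can therefore choose $\tau_1<\tau_2<\tau_1+c$ and a rational $\delta>0$ with
\[
\tau_1\lambda_1>1+2\delta,\qquad(\tau-\tau_2)|\lambda_d|>1+2\delta,\qquad
\tau h>d+2\delta.
\]
Next choose rational $\theta>0$ and $b$ with
\[
3\theta<\min\Big(\frac12,\frac{\tau_2-\tau_1}{C_A}\Big),\qquad
d+2\delta\le b<\tau h<b+\theta.
\]
Put $t_i=\lfloor\tau_i\ell\rfloor$ and $a=e^{-3\theta\ell}$.

\medskip
\textbf{Inserting the noise.}
Let $\chi_0$ be the indicator of (C1), (C3), (C4) and the condition
\begin{equation}\label{C5}
J(D_{1,t_1})\,J(D_{t_1+1,t_2})\,J(D_{t_2+1,n-1})\le e^{(b+\theta)\ell}.
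\end{equation}
It does not involve $DF(x_{t_1})$ or $DF(x_{t_2})$. Let
\[
\chi=\chi_0\cdot\min\Big(1,\big(e^{-b\ell}J(D_{1,n-1})-1\big)_+\Big).
\]
This weight vanishes unless (C2) holds. By (\ref{C5}) it is
$Ce^{\theta\ell}$-Lipschitz in each of the bounded matrices $DF(x_{t_1})$ and
$DF(x_{t_2})$. For $|\det D|=1$ we have $\|D^{-1}\|=\|\wedge^{d-1}D\|$. So
Lemmas \ref{lExp} and \ref{lIso} give $\Pr(X_0\in A,\ \chi<1)\to0$.

In the reduced chain replace $v_{t_1}$ and $v_{t_2}$ by independent copies of
$a\xi$, conditioned on $|\xi|\le R$. Call the new chain $X'$ and its kernels
$K'$. Applying Theorem \ref{tLoop} ii) twice, we get
$\|K[\chi]-K'[\chi]\|_2\to0$ almost surely. By the remark at the beginning of
Section \ref{sEnt}, this holds simultaneously for all choices of
$\delta,\theta,b,n,t_1,t_2$. So these parameters may depend on $F$ and $A$.

With errors $o(1)$ in $L^1(A\times\IT^d)$ we now have
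\[
p_n=K[\chi]+o(1)=K'[\chi]+o(1),\qquad K'[\chi]\le K'[1].
\]
Both $p_n(x,\cdot)$ and $K'[1](x,\cdot)$ are probability densities. Therefore
\begin{equation}\label{compare}
\int_A\|p_n(x,\cdot)-K'[1](x,\cdot)\|_1\,dx
=2\int_A\int\big(p_n-K'[1]\big)_+\,dy\,dx\to0.
\end{equation}

\medskip
\textbf{The new chain is in equilibrium.}
Let $Z=F(X'_{t_1})$ and $m=t_2-t_1\le c\ell$. By (\ref{shadow}), the noise
strictly between the two insertions moves $F(X'_{t_2})$ by
$O(\sigma^{4/5})=o(a)$. So, given $Z$, the law of $X'_{t_2+1}$ is within $o(1)$
of $G_aU^mG_a\delta_Z$.

The point $Z$ is uniform when $X'_0$ is. By Lemma \ref{lExp} a), on the event
$X'_0\in A$ it lies in the same piece as $F^{t_1+1}X'_0$, except with
probability $o(1)$. Also $m\ge C_A\ln(1/a)$. Lemma \ref{lMix} now shows that
the law of $X'_{t_2+1}$ given $X'_0=x$ is within $o(1)$ of $\pi_{F^{t_2+1}x}$,
on average over $x\in A$.

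The remaining $k=n-t_2-1$ steps are steps of the reduced chain, and they
preserve Lebesgue measure. They carry the uniform density on a piece $P$ to a
density bounded by $1/|P|$. By Lemma \ref{lExp} a), this density gives mass
$1-o(1)$ to $F^kP$. It is therefore within $o(1)$ of the uniform density on
$F^kP$. Hence $\int_A\|K'[1](x,\cdot)-\pi_{F^nx}\|_1\,dx\to0$. Together with
(\ref{compare}) this proves the theorem. \done

\appendix
\section{Proofs of two standard facts}

\noindent\textbf{Proof of Lemma \ref{lYom}.}
Choose $q$ with $d/q\le\delta$ and $L^{d/q}\le e^{\delta/2}$. Then choose a
large integer $N$, and then a small $r_*$. If $f$ is a composition of at most
$N$ maps from $\cK$, the lift of $y\mapsto f(r_*y)/r_*$ has first derivative at
most $L^N$ and derivatives of orders $2,\dots,q$ at most one.

For $k=0,N,2N,\dots$ less than $m$, we cover $S$ by the images of maps
$\psi:[0,1]^d\to\IR^d$ such that $\psi/r$ and $f^{(k)}\circ\psi/r_*$ are
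$q$-charts. For $k=0$, $2^d$ affine maps suffice. Given $\psi$ at time $k$, the
derivatives of $f^{(k+N)}\circ\psi/r_*$ are at most $C(d,q)L^N$. As $r_*$ is
small, the image of $f^{(k+N)}\circ\psi$ meets at most one lift of
$B(z_{k+N},r_*)$. Apply Theorem I to this lift. A composition of two $q$-charts
can be subdivided into $C(d,q)$ $q$-charts. So $\psi$ is replaced by at most
$C'(d,q)L^{Nd/q}\le e^{\delta N}$ maps of the required kind.

In the last step, which has length at most $N$, we divide by $r'$ instead of
$r_*$. This costs a further factor $(r')^{-d/q}$. We end with at most
$Ce^{\delta m}(r')^{-\delta}$ maps $\psi$ for which both $\psi/r$ and
$f^{(m)}\circ\psi/r'$ have bounded derivative. The $d$-dimensional Jacobian of
this pair of maps is then bounded. It equals
\[
|\det D\psi|\prod_i\big(r^{-2}+(r')^{-2}s_i^2\big)^{1/2}
\ \ge\ |\det D\psi|\,\frac{\|\wedge^jDf^{(m)}\|}{r^{d-j}(r')^j},
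\]
where the $s_i$ are the singular values of $Df^{(m)}$ at the image point.
Integrating over the cube and summing over $\psi$ gives the lemma. \done

\noindent\textbf{Proof of Lemma \ref{lRec}.}
By Pesin's formula and Ruelle's inequality, almost every ergodic component
$\mu$ of Lebesgue measure has entropy equal to the value of $h$ on it. Fix such
a $\mu$ with positive entropy. Choose a partition $\mathcal P$ into small cubes
such that
\[
h_\mu(F,\mathcal P)>0,\qquad
\int\mathrm{dist}(x,\partial\mathcal P)^{-1/2}\,d\mu<\infty.
\]
The first condition holds for fine grids. By Fubini's theorem, the second holds
for almost every translate of a grid.

By the Borel--Cantelli lemma, for $\mu$-almost every $x$ there is $\kappa>0$
with $\mathrm{dist}(F^ix,\partial\mathcal P)>\kappa e^{-i}$ for all $i\ge0$.
Hence the ball $B(x,\kappa(eL)^{-k})$ lies in the atom of
$\bigvee_{i<k}F^{-i}\mathcal P$ containing $x$. By Theorem II, the return time
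of $x$ to this ball is at least $\exp(kh_\mu(F,\mathcal P)/2)$ for large $k$.
This proves the claim for positive times. For negative times apply the same
argument to $F^{-1}$. \done

\end{document}
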